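\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mydef}[thm]{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title{How Long Does It Take to Approximate\\ the Distance Between Two Dense Graphs?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The edit distance between two $n$-vertex graphs is the smallest fraction of vertex pairs on which they disagree after relabeling. In 1996, Arora, Frieze and Kaplan showed how to approximate it to additive error $\eps$ in time $n^{O(\eps^{-2}\log n)}$. We prove that this running time is optimal, up to the constant in the exponent, under the randomized Gap Exponential Time Hypothesis. Under the randomized Exponential Time Hypothesis alone, we rule out a polynomial-time approximation scheme in a strong sense: time $n^{(\log n)^{1-o(1)}}$ is needed to tell distance near $0$ from distance near $1/2$, and hence to improve on the worst-case error obtained by counting edges. Both bounds also hold for the graphon metric $\delta_2^2$ and for the squared Gromov--Wasserstein distance. The same construction shows, unconditionally, that the Weisfeiler--Leman algorithm needs dimension $\Omega(\eps^{-1}\log n)$ to distinguish graphs at distance $\eps$. The proofs build on a decoupling argument that McMillan and Smith used for lower bounds in graphon estimation.
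\end{abstract}

\maketitle

\section{Introduction}

A basic way to compare two networks is to align their vertices and count the pairs on which the networks disagree. The cost of the best alignment is the \emph{graph edit distance}. If a vertex may be split among several partners, one obtains a relaxation that appears in graph limit theory and network statistics as the $\delta_1$ and $\delta_2$ metrics, and in optimal transport as the Gromov--Wasserstein distance.

This paper asks how much time is needed to approximate these distances to within a fixed additive error. Many optimization problems on dense graphs, such as maximum cut, have polynomial-time approximation schemes \cite{AKK}. For edit distance, the scheme of Arora, Frieze and Kaplan \cite{AFK} takes quasi-polynomial time $n^{O(\eps^{-2}\log n)}$. To our knowledge it has remained open whether a polynomial-time scheme exists. One cannot expect to settle the question by proving NP-hardness, since that would put NP in quasi-polynomial time.

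We show that, under standard hypotheses on the complexity of satisfiability, no such scheme exists, and that neither the factor $\log n$ nor the factor $\eps^{-2}$ in the exponent can be improved.

\subsection{Distances between graphs}

Graphs are simple, and we identify them with their adjacency matrices. Logarithms are to base $2$.

\begin{mydef}[Edit distance and its relaxation]
Let $G$ and $H$ be graphs on $n$ vertices. An \emph{overlay} is a doubly stochastic matrix $P$ indexed by $V(G)\times V(H)$, and
$$\cost(P)=\frac1{n^2}\sum_{i,j\in V(G)}\ \sum_{i',j'\in V(H)}P_{ii'}P_{jj'}\,|G_{ij}-H_{i'j'}|.$$
The \emph{edit distance} $\hat\delta_1(G,H)$ is the least cost of a permutation matrix. The \emph{fractional edit distance} $\delta_1(G,H)$ is the least cost of any overlay.
\end{mydef}

Clearly $\delta_1\le\hat\delta_1$. Since the entries are $0$ or $1$, the number $\delta_1(G,H)$ is also the square of the $\delta_2$ distance between the block graphons of $G$ and $H$. We can further regard a graph as a metric space with the uniform measure, in which adjacent vertices are at distance $2$ and other distinct vertices are at distance $1$. Pairs with $i=j$ or $i'=j'$ have total weight at most $2/n$ in the sum above. So the squared Gromov--Wasserstein distance \cite{Mem} between the two spaces, defined without the optional factor $1/2$, is $\delta_1(G,H)+O(1/n)$. Our lower bounds for $\delta_1$ therefore apply to both of these quantities.

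There is a trivial estimate of both distances. If the edge densities are $\rho\le\rho'$, then counting edges and trying a random permutation give
$$(1-\tfrac1n)(\rho'-\rho)\le\delta_1(G,H)\le\hat\delta_1(G,H)\le(1-\tfrac1n)(\rho+\rho'-2\rho\rho').$$
This interval has length at most $2\rho(1-\rho')\le 1/2$, so its midpoint has error at most $1/4$.

\subsection{Main results}

Throughout, algorithms may be randomized and must succeed with probability $2/3$. We use the following two hypotheses, in their versions for randomized algorithms.

\begin{itemize}
\item \emph{ETH} \cite{IPZ}. For some $c_0>0$, no algorithm decides the satisfiability of 3-CNF formulas with $m$ clauses in time $O(2^{c_0m})$.
\item \emph{Gap-ETH} \cite{Din,MR17}. For some $c_0>0$ and $0<\gamma<1$, no algorithm running in time $O(2^{c_0m})$ distinguishes satisfiable 3-CNF formulas with $m$ clauses from those in which every assignment violates at least $\gamma m$ clauses.
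\end{itemize}

\begin{thm}\label{gap}
Assume ETH, and fix $0<\eta<1/4$ and $0<\kappa<1$. No algorithm running in time $n^{O((\log n)^{1-\kappa})}$ can distinguish between the following two cases for $n$-vertex graphs $G$ and $H$:
$$\hat\delta_1(G,H)\le\eta\qquad\text{and}\qquad\delta_1(G,H)\ge\tfrac12-\eta .$$
\end{thm}

Thus no polynomial-time algorithm estimates either distance with a fixed error below the trivial $1/4$. Likewise, no polynomial-time algorithm approximates the largest number of agreeing pairs within a fixed factor better than $1/2$, the factor achieved by a random permutation. For small errors we determine the order of the exponent.

\begin{thm}\label{tight}
Assume Gap-ETH. There are $c,\eps_0>0$ such that, for every fixed $0<\eps\le\eps_0$, neither $\hat\delta_1$ nor $\delta_1$ can be estimated to additive error $\eps$ in time
$$O\big(n^{c\,\eps^{-2}\log n}\big).$$
\end{thm}

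The matching upper bound for $\hat\delta_1$ is the theorem of \cite{AFK}. Their method also applies to $\delta_1$, as we recall in Section~\ref{appendix}. Under Gap-ETH, both problems therefore have complexity $n^{\Theta(\eps^{-2}\log n)}$.

Our last result needs no hypothesis. It concerns the Weisfeiler--Leman algorithm, the standard combinatorial hierarchy of tests for non-isomorphism.

\begin{thm}\label{wl}
For every $0<\eps<1/2$ there is $c_\eps>0$ with the following property. For infinitely many $n$, there are $n$-vertex graphs $G,H$ with $\delta_1(G,H)\ge\eps$ that are not distinguished by the Weisfeiler--Leman algorithm of dimension $\lfloor c_\eps\log n\rfloor$. One can take $c_\eps=\Omega(1/\eps)$ as $\eps\to0$.
\end{thm}

Dahan, Grohe, Neuen and Novotn\'y \cite{DGNN} showed that dimension $O(\eps^{-1}\log n)$ suffices to distinguish graphs at edit distance $\eps$, and that dimension $\Omega(1/\eps)$ is necessary. Theorem~\ref{wl} closes this gap.

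\subsection{Techniques: Embedding Games in Pairs of Graphs}

All three theorems come from one reduction. It turns the value of a game with linear tests into the distance between two graphs, with arbitrarily small additive loss.

A \emph{test} on $x,y\in\F^\ell$ is a system of linear equations $L(x,y)=r$. We allow the \emph{trivial} test $0=0$, as well as inconsistent tests. By Gaussian elimination we may assume that $L$ takes values in $\F^{2\ell+1}$.

\begin{mydef}[Affine games]
An \emph{affine game} $\Gamma$ with $k$ questions and $\ell$-bit answers specifies a distribution $\mathcal D_{ab}$ on tests for each $1\le a\le b\le k$. Each distribution is uniform on a given list, and $\mathcal D_{aa}$ always gives the trivial test. Write $\pi_{ab}(x,y)=\pi_{ba}(y,x)$ for the probability that $(x,y)$ passes a test drawn from $\mathcal D_{ab}$. The \emph{value} of the game is
$$\val(\Gamma)=\max_{x_1,\dots,x_k\in\F^\ell}\ \frac1{k^2}\sum_{a,b\in[k]}\pi_{ab}(x_a,x_b).$$
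\end{mydef}

\begin{lem}[Embedding lemma]\label{embed}
Let $\Gamma$ be an affine game with $k$ questions and $\ell$-bit answers, where $\ell\ge1$. Let $0<\eta\le1$, and let $N$ be a multiple of $k$ with $N\ge100\,\eta^{-2}(\ell+\log N)$. In randomized time polynomial in $n=N2^\ell$ and the size of $\Gamma$, one can construct $n$-vertex graphs $G,H$ such that, with probability at least $0.99$,
$$\frac{1-\val(\Gamma)}2-\eta\ \le\ \delta_1(G,H)\ \le\ \hat\delta_1(G,H)\ \le\ \frac{1-\val(\Gamma)}2+\eta .$$
\end{lem}

Each graph consists of $N$ copies of $\F^\ell$, which we call \emph{fibers}. An answer to a question corresponds to a translation of a fiber. The difficulty is the leftmost inequality, because an overlay need not preserve fibers and need not act on them by translations.

Here we use the idea of McMillan and Smith \cite{MS}. They observed that, by Birkhoff's theorem, the cost of an overlay is an average of costs in which one permutation acts on the rows and an independent permutation acts on the columns. A union bound over pairs of permutations then shows that independent random matrices are far apart under every overlay.

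Our two graphs are strongly dependent. They are also built from only $\binom N2$ independent blocks, where $N$ is polylogarithmic in $n$ in our applications, so we cannot afford a union bound over $n!$ permutations. We instead apply Birkhoff's theorem to the $N\times N$ matrix that an overlay induces on the fibers, and keep one pair of vertices for each matched pair of fibers. This leaves $2^{O(N(\ell+\log N))}$ configurations, which is few enough. The argument is needed even if one cares only about $\hat\delta_1$.

It remains to construct hard affine games. For Theorem~\ref{gap} we pack $m$ linear equations into answers of $O(\sqrt m)$ bits, following the birthday repetition method \cite{AIM}. With shorter answers this packing gains only a factor $1/\eps$ in the exponent. To gain $1/\eps^2$ in Theorem~\ref{tight}, we check $D$ consistency conditions at once by asking for the sign of a signed sum. This shortens the answers by a factor $\sqrt D$, and shrinks the gap by a factor $\sqrt D$ instead of $D$.

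\subsection{Related work}

Arvind, K\"obler, Kuhnert and Vasudev \cite{AKKV} used \cite{AFK} to obtain a quasi-polynomial approximation scheme for the number of agreeing pairs. They also proved that the number of disagreeing pairs is NP-hard to approximate within any constant factor. Grohe, Rattan and Woeginger \cite{GRW} proved hardness of exact computation on restricted graph classes. O'Donnell, Wright, Wu and Zhou \cite{OWWZ} proved that nearly isomorphic sparse graphs are hard to align, under a hypothesis about random 3XOR. These hardness results do not apply at additive error $\eps n^2$. Dahan et al.\ \cite{DGNN} gave a polynomial-time additive scheme for graphs of bounded VC dimension. The relation between integral and fractional distances is studied by Pikhurko \cite{Pik}, who used Birkhoff's theorem to prove $\hat\delta_1\le3\delta_1$, and recently by Breitung, Gervens and Grohe \cite{BGG}.

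Birthday repetition is due to Aaronson, Impagliazzo and Moshkovitz \cite{AIM} and was developed further in \cite{MR17}. For two-prover games of size $n$ with independent questions, \cite{AIM} gives an algorithm with exponent $O(\eps^{-2}\log n)$ and a lower bound with exponent $\tilde\Omega(\eps^{-1}\log n)$. A strategy in such a game selects one answer per question, whereas an alignment must place every vertex. Lemma~\ref{embed} connects the two settings.

Several of our other ingredients have well-known sources. Encoding linear equations by translations goes back to Cai, F\"urer and Immerman \cite{CFI}. Lemma~\ref{links} is the expander replacement of \cite{PY}, and Lemma~\ref{base} uses a greedy harmonious coloring as in \cite{LM}. Lemma~\ref{repeat} is a simple case of the information-theoretic proof of parallel repetition \cite{Raz,BRRRS}. Lemma~\ref{signs} is a discrete form of the embedding of $\ell_2^D$ into $\ell_1^{O(D)}$ \cite{FLM}; such embeddings were used in hardness reductions by Regev and Rosen \cite{RR}.

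\section{Bounds for the $\delta_1$ Distance}

This section proves Lemma~\ref{embed}. Let $V=[N]\times\F^\ell$. For graphs $G,H$ on $V$, define sign matrices by $A_{ij}=1-2G_{ij}$ and $B_{ij}=1-2H_{ij}$.

A \emph{section} is a triple $S=(\sigma,\alpha,\alpha')$, where $\sigma$ is a permutation of $[N]$ and $\alpha,\alpha'\in(\F^\ell)^N$. We say that it \emph{pairs} the vertex $(p,\alpha_p)$ of $G$ with the vertex $(\sigma(p),\alpha'_p)$ of $H$, for each $p\in[N]$. Given a second section $T=(\tau,\beta,\beta')$, put
\begin{equation}\label{corr}
C(S,T)=\frac1{N^2}\sum_{p,q\in[N]}A_{(p,\alpha_p),(q,\beta_q)}\,B_{(\sigma(p),\alpha'_p),(\tau(q),\beta'_q)} .
\end{equation}
When each fiber is a single vertex, the next statement is the decoupling identity of \cite{MS}.

\begin{prop}\label{decouple}
For every overlay $P$ there is a distribution on sections such that, for independent samples $S$ and $T$ from it,
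$$1-2\cost(P)=\E\,C(S,T).$$
The sections in its support pair $i$ with $i'$ only if $P_{ii'}>0$.
\end{prop}

\begin{proof}
The $N\times N$ matrix $\bar P_{pp'}=2^{-\ell}\sum_{x,x'}P_{(p,x),(p',x')}$ is doubly stochastic. By Birkhoff's theorem there is a random permutation $\sigma$ with $\Pr(\sigma(p)=p')=\bar P_{pp'}$. Given $\sigma$, choose $(\alpha_p,\alpha'_p)$ for each $p$ with probability
$$\frac{P_{(p,\alpha_p),(\sigma(p),\alpha'_p)}}{2^\ell\,\bar P_{p\sigma(p)}}.$$
The resulting section pairs $i$ with $i'$ with probability $2^{-\ell}P_{ii'}$. By independence,
$$\E\,C(S,T)=\frac1{N^24^\ell}\sum_{i,i',j,j'}P_{ii'}P_{jj'}A_{ij}B_{i'j'}.$$
Now use $n=N2^\ell$ and $A_{ij}B_{i'j'}=1-2|G_{ij}-H_{i'j'}|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{embed}]
\emph{Construction.} Give fiber $p$ the question $a(p)=\lceil pk/N\rceil$, so that every question has $N/k$ fibers. Neither graph has edges inside a fiber. Independently for each $p<q$, draw a test $(L_{pq},r_{pq})$ from $\mathcal D_{a(p)a(q)}$ and an independent uniformly random function $\phi_{pq}:\F^{2\ell+1}\to\{\pm1\}$. Write $\omega_{\{p,q\}}$ for these choices. Set
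\begin{equation}\label{graphs}
A_{(p,x),(q,y)}=\phi_{pq}\big(L_{pq}(x,y)\big),\qquad B_{(p,x),(q,y)}=\phi_{pq}\big(L_{pq}(x,y)+r_{pq}\big),
\end{equation}
and extend $A$ and $B$ symmetrically. This defines $G$ and $H$ in polynomial time.

\emph{Expectation.} Fix sections $S$ and $T$, and let $\bar C(S,T)$ be the expectation of $C(S,T)$ over $\omega$. Put $x_p=\alpha_p+\alpha'_p$ and $y_q=\beta_q+\beta'_q$. At most $2N$ terms of \eqref{corr} have $q\in\{p,\sigma(p)\}$. Each remaining term is of one of two kinds.

If $(\sigma(p),\tau(q))\ne(p,q)$, then $\{\sigma(p),\tau(q)\}\ne\{p,q\}$, because $\sigma(p)\ne q$. The first factor is then a uniform sign independent of the second, and the term has mean zero.

If $(\sigma(p),\tau(q))=(p,q)$, the two factors are values of the same random function. By linearity, its two arguments coincide exactly when the answers $x_p$ and $y_q$ pass the test drawn for these fibers. So the term has mean $\pi_{a(p)a(q)}(x_p,y_q)$.

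Since $\pi\ge0$, we obtain
\begin{equation}\label{mean}
\bar C(S,T)\le\frac1{N^2}\sum_{p,q}\pi_{a(p)a(q)}(x_p,y_q)+\frac2N .
\end{equation}
If $\sigma$ and $\tau$ are both the identity, the terms with $p=q$ equal $1$. In that case \eqref{mean} holds with equality once $2/N$ is removed.

\emph{Concentration.} As $\sigma$ and $\tau$ are permutations, each $\omega_{\{p,q\}}$ affects at most four terms of \eqref{corr}: two through $A$ and two through $B$. Changing it therefore changes $C(S,T)$ by at most $8/N^2$. McDiarmid's inequality gives
$$\Pr\big(|C(S,T)-\bar C(S,T)|>\eta\big)\le2e^{-\eta^2N^2/16}\le 2e^{-6N(\ell+\log N)}.$$
The number of pairs of sections is $(N!\,4^{\ell N})^2\le e^{3N(\ell+\log N)}$. Hence, with probability at least $0.99$,
\begin{equation}\label{uniform}
|C(S,T)-\bar C(S,T)|\le\eta\qquad\text{for all sections $S,T$.}
\end{equation}
Fix an outcome for which \eqref{uniform} holds.

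\emph{Lower bound.} Let $P$ be any overlay, and draw $S,T$ as in Proposition~\ref{decouple}. The vectors $(x_p)$ and $(y_q)$ are now independent and identically distributed. Let $\mu_a$ be the law of $x_p$ when $p$ is a uniformly random fiber with question $a$. By \eqref{mean} and \eqref{uniform},
$$1-2\cost(P)\le\frac1{k^2}\sum_{a,b}\ \underset{(x,y)\sim\mu_a\times\mu_b}{\E}\ \pi_{ab}(x,y)+\frac2N+\eta .$$
Since $\pi_{aa}$ is constant, the first term on the right is the expected score of answers drawn independently from $\mu_1,\dots,\mu_k$. It is therefore at most $\val(\Gamma)$. As $2/N\le\eta$, we get $\cost(P)\ge(1-\val(\Gamma))/2-\eta$.

\emph{Upper bound.} Let $x^*_1,\dots,x^*_k$ be optimal answers, and let $P$ be the permutation $(p,x)\mapsto(p,x+x^*_{a(p)})$. Every section given by Proposition~\ref{decouple} has $\sigma$ equal to the identity and $x_p=x^*_{a(p)}$. Thus $\bar C(S,T)=\val(\Gamma)$, and \eqref{uniform} gives $1-2\cost(P)\ge\val(\Gamma)-\eta$.
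\end{proof}

\section{Proofs of the Main Theorems}

We now construct the games to which Lemma~\ref{embed} will be applied, always with the smallest admissible $N$. The first step expresses unsatisfiability as a failure of consistency.

Let $\Phi$ be a list of $m$ constraints, each either a clause or a linear equation on three Boolean variables. Let $u(\Phi)$ be the least number of constraints violated by an assignment. Each constraint has three \emph{slots}, one for each occurrence of a variable. A \emph{local assignment} gives a value to every slot so that each constraint is satisfied by its own slots.

We use the standard existence of expanders: for an absolute constant $d$, there are polynomial-time constructible multigraphs of every order, with maximum degree at most $d$, in which every set $U$ of at most half the vertices has at least $|U|$ outgoing edges. Place such a graph on the slots of each variable, and call its edges \emph{links}. There are at most $2dm$ links, and each constraint meets at most $3d$ of them. A local assignment \emph{breaks} a link if it gives different values to the two ends.

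\begin{lem}\label{links}
Every local assignment breaks at least $u(\Phi)$ links, and some local assignment breaks at most $3d\,u(\Phi)$.
\end{lem}

\begin{proof}
Given a local assignment, set each variable to a majority value of its slots. Every constraint that is now violated has a slot in the minority. By expansion, there are at least as many broken links as minority slots. For the second claim, start from an optimal assignment and change only the slots of the violated constraints.
\end{proof}

Next we pack a system of equations into a game. Let $\val_2(\Gamma)$ be the maximum of $k^{-2}\sum_{a,b}\pi_{ab}(x_a,y_b)$ over two possibly different lists of answers $(x_a)$ and $(y_b)$. We think of these as the strategies of two players. Clearly $\val\le\val_2$.

\begin{lem}\label{base}
There is an absolute constant $C$ with the following property. Given a system $\Phi$ of $m$ linear equations as above and an integer $h\ge1$, one can construct, in time polynomial in $m$ and $h$, an affine game $\Gamma=\Gamma(\Phi,h)$ with $2h$-bit answers and $k$ questions, where $h\le k\le C(m/h+h)$, such that
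$$1-\frac{6d\,u(\Phi)}{k^2}\le\val(\Gamma)\le\val_2(\Gamma)\le1-\frac{u(\Phi)}{k^2}.$$
Each pair of questions has a single test, which reads at most two bits of each answer.
\end{lem}

\begin{proof}
Let $F$ be the simple bipartite graph whose nodes are the equations and the links, with each link joined to the equations it meets. Its maximum degree is at most $\Delta=3d$, and it has $M\le\Delta m$ nodes.

Each node carries a two-bit label. For an equation, the label gives the values of the first two slots, and the equation determines the third. For a link, only the first bit is used. An edge of $F$ requires that this bit agree with each end of the link that lies in the given equation. These requirements are linear equations. A broken link forces a violated edge at that link, and its bit can be chosen so that only one edge is violated. So, by Lemma~\ref{links}, the least number of violated edges lies between $u(\Phi)$ and $3d\,u(\Phi)$.

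Color the nodes one at a time with $k=\lceil M/h\rceil+\Delta^2(h+1)$ colors. When coloring a node, avoid
\begin{itemize}
\item colors already used $h$ times, of which there are fewer than $M/h$;
\item colors used within distance two of the node, of which there are at most $\Delta^2$;
\item colors already joined by an edge to the color of one of its neighbors, of which there are at most $\Delta^2h$.
\end{itemize}
Some color is always available. In the end each color class is an independent set of at most $h$ nodes, and any two classes are joined by at most one edge.

The questions are the colors. An answer lists the labels of the nodes of that color. The test for two colors is the requirement on the edge joining them, and is trivial if there is no such edge. A violated edge accounts for two ordered pairs of questions, which gives the lower bound on $\val$. Given two strategies, label the equations according to the first and the links according to the second. At least $u(\Phi)$ edges are violated, and they give distinct ordered pairs of questions on which the players fail.
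\end{proof}

To widen the gap we repeat the game. The affine game $\Gamma^t$ has questions in $[k]^t$. An answer is a list of $t$ answers for $\Gamma$, and the test for $\mathbf a,\mathbf b$ is the conjunction of the tests for $(a_i,b_i)$, $i\in[t]$. Answering each coordinate separately shows that $\val(\Gamma^t)\ge\val(\Gamma)^t$. The following upper bound does not depend on the length of the answers.

\begin{lem}\label{repeat}
Let $\Gamma$ be a game from Lemma~\ref{base} with $\val_2(\Gamma)\le v\le1$. For every integer $1\le J\le t/2$,
$$\val_2(\Gamma^t)\le v^J+2J\sqrt{J/t}.$$
\end{lem}

\begin{proof}
Fix two strategies, and let $\mathbf a,\mathbf b\in[k]^t$ be independent and uniform. For $K\subseteq[t]$, let $w(K)$ be the probability that all tests in $K$ are passed. It suffices to show that whenever $|K|<J$, some $i\notin K$ satisfies
\begin{equation}\label{step}
w(K\cup\{i\})\le v\,w(K)+2\sqrt{J/t}.
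\end{equation}

Let $U$ and $U'$ be the bits that the tests in $K$ read from the first and second answer, and put $Z=(\mathbf a_K,\mathbf b_K,U,U')$. Once $\mathbf a_K$ and $\mathbf b_K$ are fixed, $U$ is a function of $\mathbf a$ and $U'$ is a function of $\mathbf b$. Hence $\mathbf a$ and $\mathbf b$ are conditionally independent given $Z$. The pairs $(a_i,b_i)$ are mutually independent, so their mutual informations with $Z$, in bits, satisfy
$$\sum_{i\notin K}I\big((a_i,b_i);Z\big)\le I\big((a_i,b_i)_{i\notin K};\,U,U'\mid\mathbf a_K,\mathbf b_K\big)\le4J .$$
Choose $i\notin K$ whose term is at most $8J/t$. Let $e(z)$ be the total variation distance between the law of $(a_i,b_i)$ given $Z=z$ and the uniform law. By the inequalities of Pinsker and Jensen, $\E\,e(Z)\le2\sqrt{J/t}$.

Given $Z=z$, the first player's $i$th question and answer are independent of the second player's. The conditional laws of each answer given its question therefore define two independently randomized strategies for $\Gamma$; on questions of probability zero we define them arbitrarily. These strategies pass with probability at most $v$ on uniform questions. So test $i$ is passed with conditional probability at most $v+e(z)$. Since $Z$ determines whether the tests in $K$ are passed, \eqref{step} follows.
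\end{proof}

We use the almost-linear-size form of H\aa stad's theorem \cite{Has} proved by Moshkovitz and Raz \cite{MR10}. For every $\zeta>0$, there is a polynomial-time reduction from 3-CNF formulas with $m_0$ clauses to systems $\Phi$ of $m\le m_0^{1+o(1)}$ linear equations over $\F$, each on three variables, such that $u(\Phi)\le\zeta m$ if the formula is satisfiable and $u(\Phi)\ge m/3$ otherwise.

\begin{proof}[Proof of Theorem \ref{gap}]
Let $v=1-1/(27C^2)$. Choose constants $J$ and then $t$ so that the bound in Lemma~\ref{repeat} is at most $\eta$. Apply the reduction above with $\zeta=\eta/(6dt)$, and let $\Gamma=\Gamma(\Phi,\lceil\sqrt m\rceil)$. Then $m\le k^2\le9C^2m$.

If the formula is satisfiable, then $\val(\Gamma^t)\ge(1-6d\zeta)^t\ge1-\eta$. Otherwise $\val_2(\Gamma)\le v$, and so $\val(\Gamma^t)\le\eta$. Apply Lemma~\ref{embed} to $\Gamma^t$ with error $\eta/2$. With probability at least $0.99$, we get $\hat\delta_1(G,H)\le\eta$ in the first case and $\delta_1(G,H)\ge1/2-\eta$ in the second.

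The answers have $O(\sqrt m)$ bits and $N$ is polynomial in $m$, so $\log n=O(\sqrt m)$. An algorithm as in the theorem, repeated a constant number of times, would decide satisfiability in time
$$m_0^{O(1)}+2^{O(m^{1-\kappa/2})}=2^{o(m_0)}.$$
This contradicts ETH.
\end{proof}

For Theorem~\ref{tight} we need a sign matrix that measures how many entries of a vector are nonzero. Write $\nu(z)$ for that number.

\begin{lem}\label{signs}
Let $\theta>0$ and $\Lambda=\lceil16/\theta^2\rceil$. For every sufficiently large $D$ there is a matrix $R\in\{\pm1\}^{\Lambda D\times D}$ such that
$$\left|\frac{\|Rz\|_1}{\Lambda D}-\sqrt{\frac{2\nu(z)}\pi}\right|\le\theta\sqrt D\qquad\text{for all }z\in\{0,\pm1\}^D .$$
\end{lem}

\begin{proof}
Choose $R$ uniformly at random. The mean of $\|Rz\|_1/(\Lambda D)$ is the expected absolute value of a sum of $\nu(z)$ independent signs. This is $(1+o(1))\sqrt{2\nu(z)/\pi}$ as $\nu(z)\to\infty$. So for large $D$ the mean is within $\theta\sqrt D/2$ of $\sqrt{2\nu(z)/\pi}$ for every $z$.

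Changing one of the $\Lambda D^2$ entries of $R$ changes $\|Rz\|_1/(\Lambda D)$ by at most $2/(\Lambda D)$. By McDiarmid's inequality, a deviation of more than $\theta\sqrt D/2$ from the mean has probability at most $2e^{-\theta^2\Lambda D/8}\le2e^{-2D}$. There are $3^D$ vectors $z$, and $2e^{-2D}3^D<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tight}]
Take $\gamma$ and $c_0$ from Gap-ETH, and put $\theta=\gamma/(50d)$. Let $D$ be a large constant, to be chosen in terms of $\eps$, and fix $R$ as in Lemma~\ref{signs}. Let $\Phi$ be a 3-CNF formula with $m$ clauses for which either $u(\Phi)=0$ or $u(\Phi)\ge\gamma m$. We may assume that $m$ is large in terms of $D$.

\emph{Grouping the links.} Let $h=\lceil\sqrt{m/D}\rceil$. Split the clauses into $Dh$ \emph{blocks} of at most $h$ clauses each. A block meets at most $3dh$ links. We can therefore color the links greedily with $6dh$ colors so that no block meets two links of the same color.

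Each color has at most $Dh$ links. Divide them into at most $h$ ordered \emph{groups} of exactly $D$ links, and discard the fewer than $D$ that remain. In total we discard at most $6dhD\le\gamma m/2$ links. The number $Q$ of groups satisfies $Q\le2dm/D$.

\emph{The game.} There is one question for each block, and one for each pair $(\chi,j)$ consisting of a color $\chi$ and a row index $j\in[\Lambda D]$. Thus
$$k=(1+6d\Lambda)Dh,\qquad k^2\le2(1+6d\Lambda)^2Dm .$$
Answers have $\ell=3h$ bits. The answer for a block has three bits per clause. We read them as the values of the clause's slots, except that the one string falsifying the clause is read as a fixed satisfying string. The answers for the blocks thus describe a local assignment, and every local assignment arises in this way. Write $\xi_s\in\{\pm1\}$ for the value of slot $s$. The answer for $(\chi,j)$ gives a sign $y_{gj}$ for each group $g$ of color $\chi$.

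Let $a$ be a block and $b=(\chi,j)$. If $a$ meets no retained link of color $\chi$, put $w_{ab}=0$. Otherwise it meets exactly one such link $f$. If $f$ is the $i$th link of group $g$, put
$$w_{ab}=\tfrac12R_{ji}\,y_{gj}\sum_{\text{ends $s$ of $f$ in $a$}}\xi_s\ \in\ \{0,\pm\tfrac12,\pm1\}.$$
In either case we can fix seven of the answer bits that determine $w_{ab}$. To draw a test for $(a,b)$, choose a uniformly random string $o\in\F^7$. With probability $(1+w_{ab}(o))/2$, require that the seven bits equal $o$; otherwise use an inconsistent test. Then $\pi_{ab}=2^{-8}(1+w_{ab})$. All other pairs of questions get the trivial test.

\emph{Its value.} For a group $g$, define $z_g\in\{0,\pm1\}^D$ by letting its $i$th entry be $(\xi_s+\xi_{s'})/2$, where $s,s'$ are the ends of the $i$th link. An entry is zero exactly when the link is broken. Summing over blocks $a$ and pairs $b=(\chi,j)$ gives
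$$\sum_{a,b}w_{ab}=\sum_{g,j}y_{gj}(Rz_g)_j .$$
The signs $y_{gj}$ can be chosen independently of one another. Hence
$$\val(\Gamma)=v_0+\frac{Y}{2^7k^2},\qquad Y=\max_\xi\sum_g\|Rz_g\|_1,$$
where the maximum is over local assignments and $v_0$ depends only on the numbers of questions of the two kinds.

If $u(\Phi)=0$, some local assignment breaks no link, so
$$Y\ge\Lambda D\cdot Q\big(\sqrt{2/\pi}-\theta\big)\sqrt D .$$
If $u(\Phi)\ge\gamma m$, every local assignment breaks at least $\gamma m/2$ retained links. Using $\sqrt\nu\le\sqrt D-(D-\nu)/(2\sqrt D)$, we get
$$Y\le\Lambda D\left(Q\big(\sqrt{2/\pi}+\theta\big)\sqrt D-\sqrt{2/\pi}\,\frac{\gamma m}{4\sqrt D}\right).$$
These two explicit thresholds differ by at least
$$\Lambda\sqrt D\,m\left(\frac\gamma4\sqrt{2/\pi}-4d\theta\right)\ge\frac{\gamma\Lambda\sqrt D\,m}{10}.$$
The corresponding thresholds for $\val(\Gamma)$ therefore differ by at least $c_1/\sqrt D$, where $c_1>0$ depends only on $\gamma$ and $d$.

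\emph{Running time.} Choose $D=\lfloor c_1^2/(100\eps^2)\rfloor$. If $\eps_0$ is small enough, then Lemma~\ref{signs} applies and $D\eps^2\ge c_1^2/200$. The gap in value is at least $10\eps$. Apply Lemma~\ref{embed} with error $\eps$. With probability at least $0.99$, an estimate of either distance to within $\eps$ determines $\val(\Gamma)$ to within $4\eps$, and so decides which case $\Phi$ is in.

Finally, $\log n=3h+O(\log m)\le4\sqrt{m/D}$ for large $m$. The construction takes time $2^{O(\sqrt m)}$, and
$$n^{c\,\eps^{-2}\log n}\le2^{16cm/(D\eps^2)}\le2^{3200\,cm/c_1^2}.$$
For $c=c_0c_1^2/3200$, which does not depend on $\eps$, an algorithm with this running time would contradict Gap-ETH.
\end{proof}

The proof of Theorem~\ref{wl} uses two known facts. The first describes the Weisfeiler--Leman algorithm by a game with pairs of pebbles. In each round Spoiler picks up one pair, Duplicator names a bijection $\psi:V(G)\to V(H)$, and Spoiler places the pair on a vertex $i$ and its image $\psi(i)$. Duplicator wins if the pebbled pairs always form a partial isomorphism. If she wins with $w+1$ pairs, then the algorithm of dimension $w$ does not distinguish $G$ from $H$ \cite{CFI,Hel}.

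The second fact is that random linear systems are far from satisfiable but locally consistent \cite{Sch}; see also \cite{AD}. There is a constant $c_2>0$ such that, for infinitely many $m$, some system $\Phi$ of $m$ three-variable equations has $u(\Phi)\ge m/3$ and admits a nonempty family $\mathcal F$ of partial assignments with the following properties:
\begin{itemize}
\item $\mathcal F$ is closed under restriction;
\item each member satisfies every equation whose variables it assigns;
\item each member that assigns fewer than $c_2m$ variables extends, within $\mathcal F$, to any further variable.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{wl}]
Take such a system $\Phi$, and construct $G,H$ from $\Gamma(\Phi,h)^t$ by \eqref{graphs}. We claim that Duplicator wins with $\lfloor c_2m/(3ht)\rfloor$ pairs of pebbles, whatever the outcome of the random choices.

A question involves at most $ht$ nodes of the graph $F$ from Lemma~\ref{base}, and hence at most $3ht$ variables. A member of $\mathcal F$ that assigns these variables determines an answer: each slot and each link takes the value of its variable, and unused bits are zero. Two answers determined by the same member pass their test.

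Duplicator maintains a member $f\in\mathcal F$ whose domain consists of the variables involved in the questions of the pebbled fibers. She ensures that every pebbled pair has the form $(p,x)\mapsto(p,x+x_p)$, where $x_p$ is the answer to $a(p)$ determined by $f$. Such pairs form a partial isomorphism. Within a fiber this is clear. Between fibers $p<q$ it follows from \eqref{graphs}, because $L_{pq}(x_p,x_q)=r_{pq}$.

When Spoiler picks up a pair, Duplicator restricts $f$ accordingly. For each fiber $p$ separately, she extends $f$ to some $f_p\in\mathcal F$ that also assigns the variables of $a(p)$. Her bijection translates fiber $p$ by the answer determined by $f_p$. If Spoiler plays in fiber $p$, she replaces $f$ by $f_p$. This proves the claim.

For any $\eps<1/2$, take $h=\lceil\sqrt m\rceil$ and choose $t$ as in the proof of Theorem~\ref{gap}, with $\eta\le1/2-\eps$. Some outcome has $\delta_1(G,H)\ge\eps$, and the number of pebble pairs is $\Omega_\eps(\sqrt m)=\Omega_\eps(\log n)$.

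For small $\eps$, put $\lambda=108C^2\eps\le1$, and take $t=1$ and $h=\lceil\sqrt{\lambda m}\rceil$. Then $k\le3C\sqrt{m/\lambda}$, so the value of the game is at most $1-\lambda/(27C^2)=1-4\eps$. Lemma~\ref{embed} with error $\eps$ gives an outcome with $\delta_1(G,H)\ge\eps$. For large $m$ we have $\log n\le3h$, and the number of pebble pairs is
$$\Omega(m/h)=\Omega(h/\lambda)=\Omega(\eps^{-1}\log n),$$
with absolute implied constants.
\end{proof}

\section{Appendix}\label{appendix}

For completeness, we recall how the sampling method of \cite{AFK} gives the upper bound for $\delta_1$ that matches Theorem~\ref{tight}.

\begin{prop}
For rational $0<\eps<1$, the distance $\delta_1(G,H)$ can be estimated to additive error $\eps$ by solving $n^{O(\eps^{-2}\log n)}$ linear programs of polynomial size.
\end{prop}

\begin{proof}
Put $e_{ii'}(P)=\frac1n\sum_{j,j'}P_{jj'}|G_{ij}-H_{i'j'}|$, so that $\cost(P)=\frac1n\sum_{i,i'}P_{ii'}e_{ii'}(P)$. Enumerate all lists of $\lceil\eps^{-2}\ln(2n)\rceil$ pairs $(j,j')$. For each list, let $\hat e_{ii'}$ be the average of $|G_{ij}-H_{i'j'}|$ over the list. Minimize $\frac1n\sum_{i,i'}P_{ii'}\hat e_{ii'}$ over the overlays $P$ that satisfy $|e_{ii'}(P)-\hat e_{ii'}|\le\eps$ for all $i,i'$. Output the least value found.

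At any feasible $P$, the objective is within $\eps$ of $\cost(P)$. The output is therefore at least $\delta_1(G,H)-\eps$. Now let $P$ be optimal, and draw the pairs of the list independently from the distribution $P/n$. By Hoeffding's inequality and a union bound, $P$ is feasible with probability at least $1/2$. So the output is at most $\delta_1(G,H)+\eps$.
\end{proof}

\end{document}
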